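\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand*\diff{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\blast}{\mathcal{S}_E}
\DeclareMathOperator*{\esslim}{ess\,lim}
\allowdisplaybreaks

\title[Convergence to the Sedov--Taylor blast wave]{Uniqueness \& large-data convergence for the Sedov--Taylor blast wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the spherically symmetric Euler system with adiabatic exponent $4/3\le\gamma\le5/3$, we study finite-energy entropy solutions which expand into a cold uniform gas. We prove that every such solution with a trace at its leading edge, in particular every locally BV one, converges for large time to the Sedov--Taylor blast wave of the same energy. No smallness is assumed, and there may be any number of secondary shocks. In the same class, the Sedov--Taylor wave is the only solution of the point explosion problem. The proof uses a monotone functional, built from a comparison flow which follows the unknown leading shock.
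\end{abstract}
\maketitle
\tableofcontents

\section{Introduction \& main results}
This paper concerns the Euler system for a polytropic gas in $\R^3$,
\begin{align}\label{euler}
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\\
\partial_t(\rho\mathbf u)+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\\
\partial_t\big(\rho(e+\frac12|\mathbf u|^2)\big)+\operatorname{div}\big(\rho(e+\frac12|\mathbf u|^2)\mathbf u+p\mathbf u\big)=0,
\end{cases}
\end{align}
where $p=(\gamma-1)\rho e$. We assume throughout that
\[
\tfrac43\le\gamma\le\tfrac53 .
\]
This range contains the radiation-dominated gas, air, and the monatomic gas. We consider spherically symmetric flows which, outside a ball, are in the cold state $\rho=1$, $\mathbf u=0$, $p=0$.

Give the label $z>0$ to the material sphere enclosing the mass $4\pi z^3/3$, let $r(t,z)$ be its radius, and write $\diff m=z^2\diff z$. The velocity, specific volume and internal energy are
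\[
u=\partial_tr,\qquad v=\frac{r^2\partial_zr}{z^2},\qquad e=\frac{pv}{\gamma-1}.
\]
The system \eqref{euler} and the entropy inequality become
\begin{gather}
\partial_t(z^2u)+\partial_z(r^2p)=2pr\partial_zr,\qquad
\partial_t\big(z^2(e+\tfrac12u^2)\big)+\partial_z(r^2pu)=0,\label{lagr}\\
\partial_t(pv^\gamma)\ge0.\label{entropy}
\end{gather}
The change of frame is valid for weak solutions wherever they are bounded and away from vacuum \cite{Wagner}.

\begin{definition}\label{blastdef}
A blast wave of energy $E\in(0,\infty)$ is a distributional solution $(r,p)$ of \eqref{lagr}, \eqref{entropy} on the open quadrant $\{t>0,z>0\}$ such that:
\begin{enumerate}
\item $r>0$ is locally Lipschitz, $p\ge0$ is locally bounded, and $v$ is locally bounded below by positive constants;
\item $\int_0^\infty(e+\frac12u^2)\diff m=E$ for almost every $t$;
\item for every $t>0$, the position of the front
\[
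R(t):=\inf\{z_0>0:\ r=z\text{ and }p=0\text{ a.e. in }(0,t)\times(z_0,\infty)\}
\]
is finite.
\end{enumerate}
\end{definition}
Thus $E$ is the energy per unit solid angle. No bound is imposed at $z=0$, so shocks may focus at the center. The function $R$ is automatically locally Lipschitz (Lemma \ref{front}). Our only further assumption is a trace along this one curve.

\begin{definition}\label{trace}
A blast wave has a trace at its front if, for almost every $t$, there is a state $(v_-,u_-,p_-)$ such that
\[
\liminf_{h\to0+}\frac1{h^2}\int_{t-h}^{t+h}\int_{R(t')-h}^{R(t')}|(v,u,p)(t',z)-(v_-,u_-,p_-)|\diff z\diff t'=0 .
\]
We denote by $\blast$ the set of blast waves of energy $E$ with this property.
\end{definition}
The property holds whenever $(v,u,p)$ is locally BV in the open quadrant \cite[Theorem 3.77]{AFP}. It also follows from the Strong Trace property of \cite{LV,CKV}.

The class $\blast$ contains the self-similar solution $(r^S,p^S)$ of Sedov, Taylor and von Neumann \cite{Sedov,Taylor,vN}, which we recall in Section \ref{profile}. Its front is $R=(Et^2/E_\gamma)^{1/5}$, where $E_\gamma$ depends only on $\gamma$. Our main result is that it attracts the whole class.

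\begin{theorem}\label{main}
Let $(r,p)\in\blast$. Then
\[
\lim_{t\to\infty}t^{-2/5}R(t)=(E/E_\gamma)^{1/5},
\]
and
\[
\esslim_{t\to\infty}\int_0^\infty\Big(|u-u^S|^2+|e-e^S|+t^{-6/5}|v-v^S|\Big)(t,z)\diff m=0 .
\]
\end{theorem}

The same argument shows that an explosion from a point has to be self-similar.

\begin{theorem}\label{unique}
Let $(r,p)\in\blast$ with $R(0+)=0$. Then $(r,p)=(r^S,p^S)$ almost everywhere.
\end{theorem}

\begin{remark}
Theorem \ref{main} is an a priori statement. We do not construct global solutions in $\blast$ from arbitrary data, and we obtain no rate of convergence. The range of $\gamma$ comes from explicit estimates and is not claimed to be optimal.
\end{remark}

The classical derivation of the Sedov--Taylor wave assumes that the flow forgets everything about its source except the energy. This is the model case of the intermediate asymptotics of Barenblatt \& Zel'dovich \cite{BZ}. It is supported by numerical solutions of \eqref{euler} \cite{TM}, and in one dimension by particle simulations \cite{CGKD}. Linear stability has been studied in the physics literature, for instance in \cite{BB,RV}. Recent rigorous work on radial self-similar shocks includes the construction of other explosion profiles \cite{CCSV} and the nonlinear stability of Guderley's converging shock \cite{Cialdea}. We know of no earlier proof of convergence to the Sedov--Taylor wave from large data, or of its uniqueness among weak solutions. Theorem \ref{main} is not perturbative: the flow may start with a strong reverse shock and a contact discontinuity, as in the supernova models of \cite{TM}.

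Comparisons between a given solution and arbitrary entropy solutions go back to Dafermos \cite{Dafermos} \& DiPerna \cite{DiPerna}. Large Riemann solutions of the one-dimensional Euler system were treated by Chen, Frid, \& Li \cite{CFL}. Leger \& Vasseur \cite{LV} and Chen, Krupa, \& Vasseur \cite{CKV} compare a weak solution having traces with a function which is not a solution, and whose shocks are moved by the weak solution itself. We borrow this idea. Trace assumptions cannot be dropped from such results in general \cite{Krupa}. We also use a variant of the virial identity, which appears for the Euler system in \cite{Sideris} and for blast waves in \cite{OM}.

In our comparison flow, each particle starts along a Sedov--Taylor trajectory at the moment when the true front reaches it. We test the momentum equation with a combination of the comparison velocity and the virial multiplier. The resulting pressure term has two parts. One is controlled pointwise, with the help of a weight. The other carries the memory of all past shock speeds, and requires an integral inequality for the path of the front.

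Section \ref{prelim} collects basic facts on blast waves and on the self-similar profile. In Section \ref{strategy} we state Proposition \ref{mainprop} and deduce both theorems from it. The weight is constructed in Section \ref{weight}, and the inequality for the front is proved in Section \ref{path}. Section \ref{final} contains the proof of Proposition \ref{mainprop}. The structure of the front is established in Appendix \ref{appendix}.

\section{Preliminaries}\label{prelim}
Fix $(r,p)\in\blast$ and set
\[
\alpha=\frac25,\qquad\eps=\frac{\gamma-1}{\gamma+1},\qquad T(z)=\inf\{t:R(t)\ge z\}.
\]
Constants $C$ may depend on the solution. The first lemma says that the front heats the gas at least as much as a strong shock of the same speed. It is proved in Appendix \ref{appendix}, which is the only place where Definition \ref{trace} is used.

\begin{lemma}\label{front}
The function $R$ is positive, nondecreasing and locally Lipschitz. For almost every $(t,z)$ with $R(0+)<z<R(t)$,
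\begin{equation}\label{heating}
pv^\gamma\ge\frac{2\eps^\gamma}{\gamma+1}R'(T(z))^2 .
\end{equation}
\end{lemma}

\begin{lemma}\label{test}
Let $U=\phi_0(t)r+\phi(t,z)$, where $\phi_0>0$ is smooth and $\phi\ge0$ is nondecreasing in $z$ and locally Lipschitz in $t$. Assume that $\phi$ and $\partial_t\phi$ are locally bounded on $(0,\infty)\times[0,\infty)$. Then, in distributions,
\[
\frac{\diff}{\diff t}\int Uu\diff m\ge\int u\,\partial_tU\diff m+\int p\,\partial_z(r^2U)\diff z,
\]
where $\partial_z$ is the pointwise derivative.
\end{lemma}
\begin{proof}
Replace $\phi$ by its average over $[z,z+\eta]$. Test the momentum equation with $\vartheta(t)h(z)U$, where $\vartheta\ge0$ is a test function and $h\ge0$ is a nondecreasing Lipschitz cutoff vanishing near $z=0$. No cutoff is needed for large $z$, where $u=p=0$. The pressure contributes $\vartheta hp\,\partial_z(r^2U)+\vartheta h'pr^2U$, and both terms are nonnegative. Drop the second. Then let $\eta\to0$ and $h\uparrow1$, using Fatou's lemma for the pressure and dominated convergence for the other terms.
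\end{proof}

The choice $U=r$ gives the virial inequality
\begin{equation}\label{virial}
\frac{\diff}{\diff t}\int ru\diff m\ge\int\big(u^2+3(\gamma-1)e\big)\diff m\ge E .
\end{equation}
Since $|\int ru\diff m|\le CR^{5/2}$, it follows that $R(t)\ge t^\alpha/C$ for all $t>0$.

If $R(0+)=0$, put $t_0=0$. Otherwise choose $t_0$ with $R(t_0)>2R(0+)$, replace $R(t)$ by $R(t_0)(t/t_0)^\alpha$ for $t<t_0$, and redefine $T$ accordingly. From now on we use the solution only for $t>t_0$, and \eqref{heating} only for $z>R(t_0)$, with the convention $R(0)=0$. Define, as functions of $\tau=\log t\in\R$,
\begin{equation}\label{Wdef}
W=\frac R{t^\alpha},\qquad w=W^5,\qquad\sigma=\frac{tR'(t)}{\alpha R}\ge0,\qquad\text{so that }\ W'=\alpha(\sigma-1)W .
\end{equation}
We write $\tau_0=\log t_0\in[-\infty,\infty)$.

\begin{lemma}\label{bounds}
We have $C^{-1}\le W\le C$ and $\sup_\tau\int_{\tau-1}^\tau\sigma^{1+2/\gamma}<\infty$.
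\end{lemma}
\begin{proof}
The lower bound was just proved. For $t>t_0$, \eqref{heating} and H\"older's inequality give
\[
\int_{R(0+)}^{R(t)}R'(T(z))^{2/\gamma}\diff m\le C\int_0^{R(t)}e^{1/\gamma}v^{1-1/\gamma}\diff m\le CR(t)^{3-3/\gamma},
\]
where the left side refers to the unmodified front. Substitute $z=R(t')$ and use H\"older's inequality in $t'$. The labels $z>R(t)/2$ contribute at least $R(t)^{3+2/\gamma}t^{-2/\gamma}/C$. Hence $R(t)^5\le Ct^2$. With both bounds on $W$, the same display gives the estimate on $\sigma$ for $\tau>\tau_0$. For $\tau<\tau_0$, $W$ is constant and $\sigma=1$.
\end{proof}

\subsection{The Sedov--Taylor profile}\label{profile}
We write the classical solution (see \cite[\S106]{LL}) in a form suited to the Lagrangian frame. Let $g_0=\alpha/\gamma$. For $0\le x\le1$, define
\begin{gather*}
\delta=g_0\eps x,\qquad g=g_0+\delta,\qquad\omega=\alpha-g=g_0\eps(\gamma+1-x),\\
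N=2\gamma+1-(3\gamma-1)\eps x,\qquad
\psi=\frac{g(2-(3\gamma-1)g)}{(\gamma-1)g^2-2\omega\delta}=\frac{(1+\eps x)N}{(\gamma-1)(1+\eps x^2)},\\
\nu=\psi\omega,\qquad\mu=\frac{\gamma-1}{2\gamma}g^2,\qquad a=g(1-g)+\nu\delta .
\end{gather*}
These become functions of $\zeta\ge0$ through $x'=-\nu x$, $x(0)=1$. On these functions a prime always denotes $\diff/\diff\zeta$, and $g(0)$, $\nu(0)$, etc.\ are the values at $\zeta=0$. Put
\[
Y=\exp\int_0^\zeta g,\qquad V=\frac{\omega}\alpha Y^3,\qquad P=\frac{2\alpha^2}{\gamma+1}\Big(\frac\eps V\Big)^\gamma .
\]
Behind the front $R=\overline Wt^\alpha$, the Sedov--Taylor wave is
\begin{equation}\label{sedov}
r=zY(\zeta),\qquad v=V(\zeta),\qquad p=\frac{z^2}{T(z)^2}P(\zeta),\qquad\zeta=\log\frac t{T(z)} .
\end{equation}
Its energy is $E_\gamma\overline W^5$, which defines $E_\gamma$. We call $\zeta$ the age of the particle. We also need
\[
\hat p=e^{3\alpha\zeta}P,\qquad q=e^{-3\alpha\zeta}Y^3,\qquad\kappa=-q'=3\omega q,\qquad k=\alpha e^{-2\zeta}Y^2 .
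\]
When $\overline W=t=1$, $\hat p$ is the pressure and $q$ is the fraction of the volume occupied by particles older than $\zeta$.

The first formula for $\psi$ gives the identities
\begin{equation}\label{id1}
a=\gamma\mu(3+\psi),\qquad a\delta+\mu\nu+\mu'=(2\alpha+g)\mu .
\end{equation}
Moreover $\hat p'=-\gamma(3+\psi)\delta\hat p$ and $(q/k)'=(2\alpha+g)q/k$. Comparing logarithmic derivatives and values at $\zeta=0$, we obtain
\begin{equation}\label{id2}
\hat pq=\frac{k\mu}\delta,\qquad\hat p'q=-ak .
\end{equation}
These are Sedov's energy integral and the momentum equation.

\begin{lemma}\label{numbers}
We have $\frac17\le\eps\le\frac14$, $0.24\le g_0\le0.3$, $0<\omega\le0.16$, and $g\le\alpha(1-\eps)$. The function $\nu$ is decreasing in $x$, and
\[
g<\tfrac12\le\nu\le2\alpha+g_0\le1.1,\qquad\gamma\psi\ge\tfrac{25}3,\qquad\eps\psi\le\tfrac53 .
\]
\end{lemma}
\begin{proof}
The first four bounds are immediate. Since $\eps<1/(\gamma+1)$,
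\begin{equation}\label{lognu}
\partial_x\log\nu=\frac\eps{1+\eps x}-\frac1{\gamma+1-x}-\frac{(3\gamma-1)\eps}N-\frac{2\eps x}{1+\eps x^2}<0 .
\end{equation}
At $x=0$ we have $\nu=2\alpha+g_0$. At $x=1$ we have $N=\gamma(7-\gamma)/(\gamma+1)$ and $\nu=\alpha\gamma(7-\gamma)/(\gamma+1)^2\ge\frac12$. Next, $\gamma\psi\ge\gamma N/(\gamma-1)\ge\gamma^2(7-\gamma)/(\gamma^2-1)$, which decreases in $\gamma$ to $25/3$. Finally,
\[
(\gamma+1)\eps\psi\le(1+\eps x)N\le2\gamma+1+(2-\gamma)\eps\le\tfrac53(\gamma+1).\qedhere
\]
\end{proof}
In particular $\delta$, $q$, $\kappa$ and $k$ decay exponentially as $\zeta\to\infty$, and $\hat p$ decreases to a limit $p_c>0$, the central pressure.

\section{The comparison flow and the monotone functional}\label{strategy}
We return to the general solution. For $0<z<R(t)$, let $\zeta=\log(t/T(z))$ and
\[
\bar r=zY(\zeta),\qquad\bar u=\partial_t\bar r=\frac{g\bar r}t,\qquad\chi=\frac{r-\bar r}t .
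\]
Here $T$ is the arrival time of the actual front, so $\bar r$ is in general not a solution, and need not even be monotone in $z$. With $\partial_\tau=t\partial_t$ at fixed $z$, we have
\begin{equation}\label{uchi}
u=\bar u+\chi+\chi_\tau,\qquad\chi(T(z),z)=0\quad\text{for }z>R(t_0).
\end{equation}
Our multiplier $U$ and a correction $G$ are
\begin{equation}\label{UG}
U=\bar u+g_0\chi=\frac{g_0r+\delta\bar r}t,\qquad G=\tfrac12\bar u^2+\tfrac12g_0\chi^2+(\bar u_\tau+g_0\bar u)\chi .
\end{equation}
The deviation of the front from self-similarity is measured by
\[
\Phi=\Phi(\sigma)=\sigma^{1+2/\gamma}-1-(1+2/\gamma)(\sigma-1).
\]
Multiplying $\sigma^{2/\gamma}\ge1+\frac2\gamma(\sigma-1)$ by $\sigma$ gives
\begin{equation}\label{Phi}
\gamma\Phi\ge2(\sigma-1)^2 .
\end{equation}

For a function $f$ of $\tau$, write $f_\zeta(\tau)=f(\tau-\zeta)$ and $K*f=\int_0^\infty K(\zeta)f_\zeta\diff\zeta$.

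\begin{definition}
A history functional is a finite linear combination of terms $W^{b_1}$ and $W^{b_1}\,K*(W^{b_2}h(\sigma))$. Here $b_1,b_2\in\R$, $|K(\zeta)|\le Ce^{-\zeta/C}$, and $h$ is continuous with $|h|\le C(1+\Phi)$. The coefficients, the exponents, $K$ and $h$ depend only on $\gamma$.
\end{definition}
By Lemma \ref{bounds}, history functionals are bounded. Suppose that $\int_\R\Phi\diff\tau<\infty$, $\tau_i\to\pm\infty$ and $W(\tau_i)\to\overline W$. Then $W(\tau_i+\cdot)\to\overline W$ locally uniformly, by \eqref{Wdef} and \eqref{Phi}. Also $|h(\sigma)-h(1)|\le\eta+C_\eta\Phi$ for every $\eta>0$. Hence the value of a history functional at $\tau_i$ tends to its value for the constant history $W\equiv\overline W$, $\sigma\equiv1$.

\begin{proposition}\label{mainprop}
There is a history functional $\mathcal H$ such that
\[
\mathcal F(\tau)=\int_0^{R}(Uu-G)\diff m-\mathcal H(\tau)
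\]
is essentially bounded on $(\tau_0,\infty)$ and satisfies there, in distributions,
\begin{equation}\label{monotone}
\mathcal F'\ge g_0\int_0^R\chi_\tau^2\diff m+\frac{g_0p_c}{25}\,w\Phi-Ce^{-(\tau-\tau_0)/C}.
\end{equation}
The last term is absent when $\tau_0=-\infty$.
\end{proposition}

We end this section by deriving the two theorems.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{mainprop} and Lemma \ref{bounds},
\begin{equation}\label{finite}
\int_{\tau_0}^\infty\Big(\Phi+\int_0^R\chi_\tau^2\diff m\Big)\diff\tau<\infty .
\end{equation}
Call a time good if it is a Lebesgue point of $t\mapsto u(t)\in L^2(\diff m)$, the energy equals $E$, and \eqref{heating} holds for almost every $z$. Almost every time is good. Take good times $\lambda_i\to\infty$ and rescale:
\[
r_i(t,z)=\lambda_i^{-\alpha}r(\lambda_it,\lambda_i^\alpha z),\qquad p_i(t,z)=\lambda_i^{2-2\alpha}p(\lambda_it,\lambda_i^\alpha z).
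\]
This preserves $\blast$ and translates the integrand of \eqref{finite} in $\tau$. Along a subsequence, $W_i\to\overline W>0$ locally uniformly and $\sigma_i\to1$ in $L^2_{\rm loc}$. Let $(r_*,p_*)$ be the wave \eqref{sedov} with this $\overline W$, and let $E_*=E_\gamma\overline W^5$.

\emph{Step 1: positions and velocities.} We have $T_i\to T_*$ locally uniformly. So $\bar r_i\to r_*$ and $\bar u_i\to u_*$ pointwise behind the limiting front, and these functions are uniformly bounded for $t\in[\frac12,2]$. By \eqref{finite}, $\partial_\tau\chi_i\to0$ in $L^2$ on bounded intervals of $\tau$. Integrating from the front, by \eqref{uchi}, we get $\chi_i\to0$ in $L^2$ away from $z=0$. Near $z=0$, $\chi_i$ is uniformly bounded. Therefore
\[
r_i-r_*\to0,\qquad u_i\to u_*\qquad\text{in }L^2\big([\tfrac12,2];L^2(\diff m)\big).
\]
The $r_i$ are equi-Lipschitz in $t$ for the $L^2(\diff m)$ distance and monotone in $z$. Also $r_*$ is continuous, with $r_*(t,0+)=0$. Hence $r_i\to r_*$ uniformly for $t\in[\frac12,2]$.

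Now pass to the limit in the first inequality of \eqref{virial}, using $\int e_i\diff m=E-\frac12\int u_i^2\diff m$. That inequality is an equality for $(r_*,p_*)$. We conclude that $E\le E_*$.

\emph{Step 2: the time $t=1$.} Let $\phi\in C_c^1((0,\infty))$. For large $i$, the function $\phi(r_i)$ vanishes near $z=0$ when $t\in[\frac12,2]$, and
\[
\frac{\diff}{\diff t}\int\phi(r_i)u_i\diff m=\int\Big(\phi'(r_i)u_i^2+p_iv_i\Big(\phi'(r_i)+\frac{2\phi(r_i)}{r_i}\Big)\Big)\diff m
\]
is uniformly bounded. Together with Step 1, this gives $u_i(1)\rightharpoonup u_*(1)$ in $L^2(\diff m)$. In the rest of the proof $t=1$. Weak lower semicontinuity and $E\le E_*$ give
\begin{equation}\label{limsup}
\limsup\int_0^\infty e_i\diff m\le\int_0^{\overline W}e_*\diff m .
\end{equation}

By \eqref{heating}, along a further subsequence, $\liminf p_iv_i^\gamma\ge p_*v_*^\gamma$ almost everywhere in $(0,\overline W)$. The function $v\mapsto p_*v_*^\gamma v^{1-\gamma}/(\gamma-1)+p_*v$ is strictly convex, with its minimum at $v_*$. Thus
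\[
\liminf\,(e_i+p_*v_i)\ge e_*+p_*v_*\qquad\text{a.e. in }(0,\overline W).
\]
The function $p_*$ extends to a positive continuous function on $[0,\overline W]$, and $v_i\diff m=\diff(r_i^3/3)$. So $\int_0^{\overline W}p_*v_i\diff m\to\int_0^{\overline W}p_*v_*\diff m$. With \eqref{limsup}, it follows that $e_i+p_*v_i\to e_*+p_*v_*$ in $L^1((0,\overline W),\diff m)$. By strict convexity, $v_i\to v_*$ and $e_i\to e_*$ in measure on this interval, and then in $L^1$ by domination.

On $(\overline W,\infty)$, we have $e_i\to0$ in $L^1$ by \eqref{limsup}. Also $v_i-1\to0$ in $L^1$ there, since $R_i\to\overline W$ and $r_i\to r_*$ uniformly. Finally,
\[
\lim\tfrac12\int u_i^2\diff m=E-\int e_*\diff m\le\tfrac12\int u_*^2\diff m .
\]
Hence $u_i\to u_*$ strongly and $E=E_*$. The limit is therefore $(r^S,p^S)$ for every subsequence. Scaling back, and using the continuity of $R$, proves the theorem.
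\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Now $\tau_0=-\infty$, and the preceding proof applies equally to good times $\lambda_i\to0$. Thus $\mathcal F$ has the same essential limit at $-\infty$ and at $+\infty$, namely its value on $(r^S,p^S)$. By \eqref{monotone}, $\Phi=0$ and $\chi_\tau=0$. So $W\equiv(E/E_\gamma)^{1/5}$, and \eqref{uchi} gives $r=r^S$. Then $e\ge e^S$ by \eqref{heating}. The two energies are equal, so $e=e^S$.
\end{proof}

\section{Construction of the weight $L$}\label{weight}
Let $\beta=3(\gamma-1)g_0=3(\omega+\delta)$. We define $L=L_1+L_2$, where
\[
L_1=\mu(3\gamma-2+\gamma\psi)=a-2\mu,\qquad L_2=\beta(\hat p-p_c)\frac qk .
\]
Both functions are positive. They are bounded, since $L_2=\beta\mu(1-p_c/\hat p)/\delta$ and $\log(\hat p/p_c)\le C\delta$. We also set
\[
c=(2-g-g_0)a-a',\qquad M=\mu(\alpha+5\omega+\nu).
\]

\begin{lemma}\label{Lprop}
We have $2\mu\nu-L'+(2\alpha+g)L=c$ and $0\le-L'\le2M$.
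\end{lemma}
\begin{proof}
By \eqref{id2},
\begin{equation}\label{L2ode}
L_2'=(2\alpha+g)L_2-\beta a .
\end{equation}
Using $L_1=a-2\mu$ and \eqref{id1}, we find
\[
2\mu\nu-L'+(2\alpha+g)L=(2\alpha+g+\beta-2\delta)a-a'=c .
\]

\emph{Monotonicity.} Each term in \eqref{lognu} decreases with $x$. So $\partial_x\log(x\nu)$ is at least its value at $x=1$, which is
\[
\frac{(\gamma-1)(9-7\gamma)}{2\gamma(7-\gamma)}\ge-\frac{\gamma-1}{4\gamma}\ge-\frac{7\eps}{16}.
\]
As $x\nu\le1.1$, we get $\partial_x(x\nu)\ge-\eps/2$. Since $1-2g\ge\frac15+\frac45\eps$,
\[
\frac{\diff a}{\diff g}=1-2g+\partial_x(x\nu)\ge\frac15+\frac{3\eps}{10}>0.24 .
\]
On the other hand, $2\diff\mu/\diff g\le4\alpha(\gamma-1)/(\gamma(\gamma+1))\le0.24$. Thus $L_1$ increases with $x$, that is, $L_1'\le0$.

Let $b=a/(2\alpha+g)$. We have $g(1-g)\le(2\alpha+g)/5$, the difference being $\omega^2$. Together with $\nu\le2\alpha+g$, this gives $b\le\frac15+\delta\le\diff a/\diff g$. Hence $b$ increases with $x$. Solve \eqref{L2ode} from $\zeta=\infty$, using that $L_2$ is bounded, and integrate by parts. The result is
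\begin{equation}\label{L2prime}
-L_2'(\zeta)=\beta(2\alpha+g(\zeta))\int_\zeta^\infty(-b'(\eta))\exp\Big(-\int_\zeta^\eta(2\alpha+g)\Big)\diff\eta\ge0 .
\end{equation}

\emph{The upper bound.} The exponential in \eqref{L2prime} is at most $x(\eta)/x(\zeta)$. Regard $a$ and $b$ as functions of $x$. Since $g$ increases and $\nu$ decreases with $x$,
\begin{align*}
-L_2'&\le\frac{\beta(2\alpha+g)}x\int_0^x\big(b(x)-b(y)\big)\diff y\le\frac\beta x\int_0^x\big(a(x)-a(y)\big)\diff y\\
&\le\frac{\beta\delta}2(1-2g_0+\nu).
\end{align*}
Here $\beta\delta/\mu=6\gamma\eps x/(1+\eps x)^2\le1.6$. So $-L_2'\le\mu(0.8\nu+0.42)$.

Next, $-L_1'=\nu x\partial_xL_1$, and
\[
\frac{x\partial_xL_1}\mu=\frac{2(3\gamma-2)\eps x}{1+\eps x}+\frac{\gamma xB}{(\gamma+1)(1+\eps x^2)},
\]
where
\[
B=3N-(3\gamma-1)(1+\eps x)-2xN\frac{1+\eps x}{1+\eps x^2}\le3\gamma+4-2(2\gamma+1)x .
\]
The first fraction is at most $6\eps$. The second is at most
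\[
\frac\gamma{\gamma+1}\cdot\frac{(3\gamma+4)^2}{8(2\gamma+1)}\le\frac{1215}{832}<\frac32,
\]
because both factors increase with $\gamma$. Since $\eps\nu\le\frac53\omega$, we obtain $-L_1'\le\mu(10\omega+1.5\nu)$. Adding the two bounds and using $\nu\le1.1$,
\[
-L'\le\mu(10\omega+2\nu+0.75)\le2M.\qedhere
\]
\end{proof}

For $\sigma\ge0$ and $J,X>0$, define
\begin{align*}
\mathcal P&=\sigma^2J^{-\gamma}\Big(\frac{2\mu\omega\sigma J}X+\mu X^2(\alpha\sigma+\nu-g)+\frac{\omega L_2}{\gamma-1}\sigma J\Big),\\
\mathcal C&=-\frac{L'}2X^2+\sigma L\Big(\frac{3\alpha}2X^2+\frac{\omega J}X\Big).
\end{align*}
In Section \ref{final}, $\mathcal P$ will be a part of the pressure term, and $\mathcal C$ will give an exact derivative in $\zeta$.

\begin{proposition}\label{pointwise}
There are bounded functions $c_1,c_2$ of $\zeta$ such that, for all $\sigma\ge0$ and $J,X>0$,
\[
\mathcal P+\mathcal C\ge c\,\sigma(X-1)+c_1\sigma+c_2,
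\]
with equality when $\sigma=J=X=1$.
\end{proposition}
\begin{proof}
By continuity we may assume $\sigma>0$. Let $\omega_2=\omega L_2/(\gamma-1)$ and $c_2=-2\omega_2-M-L'/2$. Then
\[
\frac{\mathcal P+\mathcal C-c_2}\sigma=I_1+I_2+\frac{3\alpha}2LX^2,
\]
where
\begin{align*}
I_1&=2\mu\omega\frac{\sigma^2}{J^{\gamma-1}X}+\mu\alpha\frac{\sigma^2X^2}{J^\gamma}+\mu(\nu-g)\frac{\sigma X^2}{J^\gamma}+\omega L_1\frac JX-\frac{L'}2\frac{X^2}\sigma+\Big(M+\frac{L'}2\Big)\frac1\sigma,\\
I_2&=\omega_2\Big(\frac{\sigma^2}{J^{\gamma-1}}+(\gamma-1)\frac JX+\frac2\sigma\Big).
\end{align*}
By Lemmas \ref{numbers} and \ref{Lprop}, every monomial has a nonnegative coefficient. We apply the weighted inequality of arithmetic and geometric means to each sum. In both cases the powers of $\sigma$ and of $J$ cancel, in $I_1$ by the definitions of $M$ and $L_1$. This gives
\[
I_2\ge(\gamma+2)\omega_2X^{-\frac{\gamma-1}{\gamma+2}}\ge(\gamma+2)\omega_2-\omega L_2(X-1),
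\]
and $I_1\ge SX^d$, where
\[
S=\mu\big((3\gamma+6)\omega+(\gamma+2)\nu+\alpha\big),\qquad Sd=2\mu\nu-\omega L_1-L' .
\]

For every real $d$, we have $X^d\ge1+d(X-1)-(X-1)^2$. For $d\notin(0,1)$ this follows from convexity. For $d\in(0,1)$, multiply $X^{d-1}\ge1+(d-1)(X-1)$ by $X$. Furthermore, Lemma \ref{numbers} gives
\[
S\le\mu\big(11\cdot0.16+\tfrac{11}3\cdot1.1+0.4\big)\le6.2\,\mu=\tfrac35\big(2+\tfrac{25}3\big)\mu\le\tfrac{3\alpha}2L .
\]
Expand $X^2=1+2(X-1)+(X-1)^2$ and add the estimates. The coefficient of $(X-1)^2$ is $\frac{3\alpha}2L-S\ge0$. The coefficient of $X-1$ is $2\mu\nu-L'+(3\alpha-\omega)L$, which equals $c$ by Lemma \ref{Lprop}. The claim follows with $c_1=S+(\gamma+2)\omega_2+\frac{3\alpha}2L$.
\end{proof}

\section{An inequality for the path of the front}\label{path}
This section uses only \eqref{Wdef} and Lemma \ref{bounds}. We write $f_1\simeq f_2$ if $f_1-f_2$ is the derivative of a history functional. We write $f_1\succeq f_2$ if $f_1-f_2$ is at least such a derivative. For example,
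\begin{equation}\label{rules}
w\sigma\simeq w,\qquad K*(wh(\sigma))\simeq\Big(\int_0^\infty K\Big)wh(\sigma).
\end{equation}
The first relation is $w'=2(\sigma-1)w$. For the second, differentiate $\widetilde K*(wh(\sigma))$ with $\widetilde K(\zeta)=\int_\zeta^\infty K$. Define
\[
\theta=2-\frac2\gamma,\qquad F=W^\theta,\qquad f=W^{5-\theta},\qquad H=\sigma^{1+2/\gamma}f,\qquad\mathcal N=\kappa*H,\qquad n=\frac{\mathcal N}f .
\]

\begin{proposition}\label{pathprop}
We have $w(n^\gamma-1)\succeq\frac1{25}w\Phi$.
\end{proposition}
\begin{proof}
\emph{Step 1: comparison with an exponential kernel.} Let
\[
j=q-\frac\kappa\beta=\frac{3\delta q}\beta,\qquad\varrho=\nu+3\omega .
\]
Then $j(0)=1/(\gamma+1)$ and $j'=-\varrho j$. The function $\varrho$ increases with $\zeta$ to $\varrho_\infty=2-2g_0>1$. Differentiating $\mathcal N/\beta=q*H-j*H$ gives
\[
\mathcal N+\frac{\mathcal N'}\beta=H+\int_0^\infty\varrho j\,(H_\zeta-H)\diff\zeta .
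\]
Let $y=1-\frac23(\sigma-1)$. Since $F'=\alpha\theta(\sigma-1)F$ and $\alpha\theta=\frac23\beta$, the left side multiplied by $F$ is $\simeq wyn$. Also $wy\simeq w$. Next,
\[
H=f+\ell f'+f\Phi,\qquad\ell=\frac{3-\theta}{\alpha(5-\theta)}>1,
\]
so that $FH\simeq w+w\Phi$. Therefore
\begin{equation}\label{step1}
wy(n-1)\simeq w\Phi+\int_0^\infty\varrho j\,F(H_\zeta-H)\diff\zeta .
\end{equation}

\emph{Step 2: the contribution of $f\Phi$.} Put $s=\alpha\theta$. Since $\sigma\ge0$, we have $W_\zeta\le e^{\alpha\zeta}W$. Hence $F(f\Phi)_\zeta\ge e^{-s\zeta}(w\Phi)_\zeta$. By \eqref{rules}, the contribution of $f\Phi$ to the integral in \eqref{step1} is $\succeq-\Gamma_1w\Phi$, where
\[
\Gamma_1=\int_0^\infty\varrho j(1-e^{-s\zeta})\diff\zeta=s\int_0^\infty je^{-s\zeta}\diff\zeta .
\]

\emph{Step 3: the contribution of $f+\ell f'$.} Let $D(\zeta)=F'(f-f_\zeta)$. Integrate by parts in $\zeta$ and then in $\tau$, and use $F'f\simeq0$. This gives
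\[
\int_0^\infty\varrho jF(f_\zeta-f)\diff\zeta=-F\,(j*f)'\simeq-\int_0^\infty jD\diff\zeta .
\]
By Young's inequality, $F(f_\zeta-f)\le\frac{5-\theta}5(w_\zeta-w)$. With \eqref{rules}, this shows that $\int jD\diff\zeta\succeq0$. Similarly, $\int\varrho jF(f_\zeta'-f')\diff\zeta\simeq\int\varrho jD\diff\zeta$. Since $\ell\varrho_\infty>1$, the whole contribution is
\[
\simeq\int_0^\infty(\ell\varrho-1)jD\diff\zeta\succeq-\ell\int_0^\infty(\varrho_\infty-\varrho)jD\diff\zeta .
\]
Now $Ff_\eta=\sqrt{ww_\eta}\,(W_\eta/W)^{5/2-\theta}\le e^{(1-s)\eta}\sqrt{ww_\eta}$. With $Z=w(\sigma-1)^2$, it follows that
\begin{align*}
D(\zeta)&=s\alpha(5-\theta)\int_0^\zeta Ff_\eta(\sigma-1)(\sigma_\eta-1)\diff\eta\\
&\le s\alpha(5-\theta)\int_0^\zeta e^{(1-s)\eta}\,\frac{Z+Z_\eta}2\diff\eta .
\end{align*}
We apply \eqref{rules} once more; Step 5 shows that the kernel decays exponentially. Since $\gamma\ell\alpha(5-\theta)=\gamma+2$, Steps 1--3 give
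\begin{equation}\label{step3}
\gamma wy(n-1)\succeq\gamma(1-\Gamma_1)w\Phi-\Gamma_2Z,
\end{equation}
where
\[
\Gamma_2=(\gamma+2)s\int_0^\infty(\varrho_\infty-\varrho)j\int_0^\zeta e^{(1-s)\eta}\diff\eta\diff\zeta .
\]

\emph{Step 4: convexity in $n$.} Let $\gamma'=\gamma/(\gamma-1)>2$. Minimizing over $n\ge0$,
\[
n^\gamma-1-\gamma y(n-1)\ge-\Psi(y),\qquad\Psi(y)=(\gamma-1)y_+^{\gamma'}+1-\gamma y .
\]
We have $\Psi(1)=\Psi'(1)=0$, and $\Psi''=\gamma'y_+^{\gamma'-2}$ is nondecreasing. So $\Psi(y)/(y-1)^2$ is nondecreasing. Since $y\le\frac53$, we get $\Psi(y)\le\Gamma_3(\sigma-1)^2$, with
\[
\Gamma_3=\Psi(\tfrac53)=\gamma'\int_1^{5/3}(\tfrac53-\eta)\eta^{\gamma'-2}\diff\eta .
\]
Combining this with \eqref{step3} and \eqref{Phi},
\begin{equation}\label{step4}
w(n^\gamma-1)\succeq\frac\gamma2\big(2-2\Gamma_1-\Gamma_2-\Gamma_3\big)w\Phi .
\end{equation}

\emph{Step 5: the constants.} For $\frac43\le\gamma\le\frac53$ we have
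\[
\varrho(0)=\alpha\frac{2\gamma^2+7\gamma-3}{(\gamma+1)^2}\ge0.72,\qquad
\varrho(0)+\nu(0)=\alpha\frac{\gamma^2+14\gamma-3}{(\gamma+1)^2}\ge1.28 .
\]
Both $\varrho$ and $\nu$ increase with $\zeta$. So $(\gamma+1)j\le e^{-0.72\zeta}$ and $(\gamma+1)xj\le e^{-1.28\zeta}$. From $\nu\ge g_0N(1-\frac x{\gamma+1})$ we get
\[
\varrho_\infty-\varrho=2\alpha+g_0-\nu+3\delta\le Ax,\qquad A=\alpha\Big(3-\frac1\gamma-\frac1{\gamma+1}\Big).
\]
Consequently
\[
\Gamma_1\le\frac1{\gamma+1}\cdot\frac s{0.72+s},\qquad\Gamma_2\le\frac{\gamma+2}{\gamma+1}\cdot\frac A{1.28}\cdot\frac s{0.28+s}.
\]
The numbers $s$ and $A$ increase with $\gamma$, and $\Gamma_3$ decreases. Bounding each factor by its value at the appropriate endpoint gives the following upper bounds.
\[
\begin{array}{c|ccccc|c}
 &s&A&\Gamma_1&\Gamma_2&\Gamma_3&2\Gamma_1+\Gamma_2+\Gamma_3\\ \hline
4/3\le\gamma\le7/5&8/35&0.75&0.105&0.38&1.35&1.94\\
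7/5\le\gamma\le5/3&8/25&0.81&0.130&0.48&1.06&1.80
\end{array}
\]
The coefficient in \eqref{step4} is thus at least $0.03\gamma\ge\frac1{25}$.
\end{proof}

\section{Proof of Proposition \ref{mainprop}}\label{final}
For $z<R(t)$, Lemma \ref{bounds} gives $r,\bar r\le Ct^\alpha$. So $U$, $\bar u$, $\bar u_\tau$ and $\chi$ are $O(t^{\alpha-1})$. The mass behind the front is $O(t^{3\alpha})$, and $5\alpha=2$. By the energy bound, $\int_0^R(Uu-G)\diff m$ is bounded. It remains to prove \eqref{monotone}.

Fix $\tau>\tau_0$. We parametrize the gas behind the front by $z=R(te^{-\zeta})$, $\zeta>0$, so that $|\diff z|=\alpha\sigma_\zeta z\diff\zeta$. Let $\bar r=zY(\zeta)$ and
\[
X=\frac r{\bar r},\qquad J=\frac v{V(\zeta)} .
\]
Where $\sigma_\zeta>0$, $\zeta$ is the age of $z$. Where $\sigma_\zeta=0$, the value of $J$ plays no role and we take $J=1$. From the definitions,
\begin{equation}\label{jacobians}
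\frac{\bar r^2}{t^2}\diff m=kw_\zeta\sigma_\zeta\diff\zeta,\qquad
r^2|\diff r|=v\diff m=\bar r^3\omega\sigma_\zeta J\diff\zeta=\frac{t^{3\alpha}}3\kappa W_\zeta^3\sigma_\zeta J\diff\zeta .
\end{equation}
By \eqref{heating} and \eqref{id2},
\begin{equation}\label{plower}
p\bar r^3\ge\sigma_\zeta^2J^{-\gamma}w_\zeta\,\hat pq=\sigma_\zeta^2J^{-\gamma}w_\zeta\frac{k\mu}\delta\qquad\text{for }\zeta<\tau-\tau_0 .
\end{equation}
Below, $\mathcal P$ and $\mathcal C$ are evaluated at $(\sigma_\zeta,J,X)$.

Since $\nu>g$, the function $\delta Y$ decreases with $\zeta$. Hence $\delta\bar r$ is nondecreasing in $z$. Extend it by $\delta(0)z$ for $z>R(t)$. Then Lemma \ref{test} applies to the multiplier \eqref{UG}:
\begin{equation}\label{tested}
\frac{\diff}{\diff\tau}\int_0^RUu\diff m\ge\int_0^RU_\tau u\diff m+t\int_0^Rp\,\partial_z(r^2U)\diff z .
\end{equation}

\emph{The kinetic term.} We have $\bar u_\tau=-a\bar r/t$ and $\bar u_{\tau\tau}=-(a'+(g-1)a)\bar r/t$. By \eqref{uchi},
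\begin{align*}
U_\tau u&=g_0\chi_\tau^2+G_\tau+\big((1-g_0)\bar u_\tau-\bar u_{\tau\tau}\big)\chi\\
&=g_0\chi_\tau^2+G_\tau-c\,\frac{\bar r^2}{t^2}(X-1).
\end{align*}
At the front $G=g(0)^2R^2/(2t^2)$, and $\frac{\diff}{\diff\tau}(R^3/3)=\alpha\sigma R^3$. Thus
\begin{equation}\label{kinetic}
\begin{split}
\int_0^RU_\tau u\diff m={}&g_0\int_0^R\chi_\tau^2\diff m+\frac{\diff}{\diff\tau}\int_0^RG\diff m-\frac\alpha2g(0)^2w\sigma\\
&-\int_0^\infty kw_\zeta\,c\,\sigma_\zeta(X-1)\diff\zeta .
\end{split}
\end{equation}

\emph{The pressure term.} Where $\sigma_\zeta>0$, \eqref{jacobians} gives
\[
t\,\partial_z(r^2U)\,|\diff z|=\bar r^3\Big(3g_0\omega\sigma_\zeta J+\frac{2\delta\omega\sigma_\zeta J}X+\delta X^2(\alpha\sigma_\zeta+\nu-g)\Big)\diff\zeta .
\]
All terms are nonnegative, so we may insert \eqref{plower}. In the first term we separate the central pressure, by writing
\[
3g_0\omega\hat pq=g_0p_c\kappa+\frac{k\omega L_2}{\gamma-1}.
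\]
We obtain
\begin{equation}\label{pressure}
t\int_0^Rp\,\partial_z(r^2U)\diff z\ge g_0p_c\int_0^{\tau-\tau_0}\kappa w_\zeta\sigma_\zeta^3J^{1-\gamma}\diff\zeta+\int_0^{\tau-\tau_0}kw_\zeta\mathcal P\diff\zeta .
\end{equation}
The volume $\int_0^Rv\diff m$ is at most $R^3/3$. By \eqref{jacobians}, this says $\int_0^\infty\kappa W_\zeta^3\sigma_\zeta J\diff\zeta\le W^3$. H\"older's inequality now gives
\begin{equation}\label{holder}
\int_0^{\tau-\tau_0}\kappa w_\zeta\sigma_\zeta^3J^{1-\gamma}\diff\zeta\ge W^{-3(\gamma-1)}\Big(\int_0^{\tau-\tau_0}\kappa H_\zeta\diff\zeta\Big)^\gamma\ge wn^\gamma-Cq(\tau-\tau_0).
\end{equation}
In the last step we used that $\mathcal N$ is bounded and that $H$ is constant before $\tau_0$.

\emph{The weight.} The function $\frac12Lkw_\zeta X^2=\frac\alpha2Lz^3r^2/t^2$ is locally Lipschitz in $\zeta$ and tends to $0$ at infinity. By \eqref{jacobians}, its derivative is $-kw_\zeta\mathcal C$. Since $X=1$ at the front,
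\[
\int_0^\infty kw_\zeta\mathcal C\diff\zeta=\frac\alpha2L(0)w .
\]
For $\zeta<\tau-\tau_0$ we apply Proposition \ref{pointwise}. For $\zeta>\tau-\tau_0$ we have $\sigma_\zeta=1$ and $\mathcal C\ge X^2/C$, so that $\mathcal C\ge c(X-1)+c_1+c_2-C$. Therefore
\begin{equation}\label{shell}
\begin{split}
\int_0^{\tau-\tau_0}kw_\zeta\mathcal P\diff\zeta\ge{}&\int_0^\infty kw_\zeta\big(c\,\sigma_\zeta(X-1)+c_1\sigma_\zeta+c_2\big)\diff\zeta\\
&-\frac\alpha2L(0)w-C\int_{\tau-\tau_0}^\infty k\diff\zeta .
\end{split}
\end{equation}

\emph{Conclusion.} Combine \eqref{tested}--\eqref{shell}. The terms containing $X-1$ cancel, and
\begin{equation}\label{sum}
\frac{\diff}{\diff\tau}\int_0^R(Uu-G)\diff m\ge g_0\int_0^R\chi_\tau^2\diff m+g_0p_cwn^\gamma+\mathcal L-Ce^{-(\tau-\tau_0)/C},
\end{equation}
where
\[
\mathcal L=(kc_1)*(w\sigma)+(kc_2)*w-\frac\alpha2L(0)w-\frac\alpha2g(0)^2w\sigma .
\]
By \eqref{rules}, $\mathcal L\simeq c_*w$, where $c_*$ is the value of $\mathcal L$ for $w\equiv\sigma\equiv1$.

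To find $c_*$, apply the computation to the wave \eqref{sedov} with $\overline W=1$. Then $\tau_0=-\infty$ and $\sigma=J=X=n=1$. Equality holds in \eqref{tested}, because $U$ is locally Lipschitz and $pr^2U\to0$ at the center. Equality also holds in \eqref{plower}, in \eqref{holder}, and in Proposition \ref{pointwise}. The left side of \eqref{sum} vanishes by self-similarity. Hence $c_*=-g_0p_c$.

For the general solution, Proposition \ref{pathprop} therefore gives
\[
g_0p_cwn^\gamma+\mathcal L\simeq g_0p_c\,w(n^\gamma-1)\succeq\frac{g_0p_c}{25}w\Phi .
\]
Inserting this in \eqref{sum} proves \eqref{monotone}.\qed

\appendix
\section{Proof of Lemma \ref{front}: the front is a strong shock}\label{appendix}
Here $R$ is the unmodified front. It is nondecreasing by definition, and positive because $E>0$. On compact subsets of the quadrant, the energy flux satisfies $|r^2pu|\le Cz^2(e+\frac12u^2)$. Integrating the energy equation over $\{z>R(t_1)+C(t-t_1)_+\}$ shows that the gas remains undisturbed in this region for $t$ near $t_1$. So $R$ is locally Lipschitz, and $r(t,R(t))=R(t)$.

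\emph{Step 1: the possible traces.} Let $t_1$ be a time at which $D=R'(t_1)>0$ exists and Definition \ref{trace} holds. Let $z_1=R(t_1)$. Blow up \eqref{lagr} and the identity $\partial_t(z^2v)=\partial_z(r^2u)$ at $(t_1,z_1)$, along the scales provided by Definition \ref{trace}. We obtain the Rankine--Hugoniot relations
\[
u_-=D(1-v_-),\qquad p_-=Du_-,\qquad D(e_-+\tfrac12u_-^2)=p_-u_- .
\]
Thus either $u_-=p_-=0$, or
\begin{equation}\label{strongshock}
v_-=\eps,\qquad p_-=\frac{2D^2}{\gamma+1}.
\end{equation}

\emph{Step 2: the trivial trace does not occur.} We use an iteration of De Giorgi type. Suppose that $u_-=0$. Then, along a sequence $h\to0$,
\begin{equation}\label{small}
\int_{t_1}^{t_1+h}\int_{z_1}^\infty|u|\diff z\diff t=o(h^2).
\end{equation}
By decreasing $h$ slightly, we may assume that $t_2=t_1+h$ avoids any given null set. By \eqref{entropy} and the local bounds on $v$, we then have $p(t,z)\le Ce(t_2,z)$ for almost every $t\in(t_1,t_2)$ and $z>z_1$. Define the nonincreasing function
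\[
\mathcal E(z)=\int_z^\infty e(t_2,\cdot)\diff m+\frac1h\int_{t_1}^{t_2}\int_z^\infty u^2\diff m\diff t .
\]
The gas in $z>z_1$ has no energy before $t_1$. So the energy equation gives, for almost every $z>z_1$,
\begin{equation}\label{flux}
\mathcal E(z)\le C\int_{t_1}^{t_2}p|u|(t,z)\diff t\le Ce(t_2,z)\int_{t_1}^{t_2}|u|(t,z)\diff t .
\end{equation}
Integrate the square root of \eqref{flux} over $(z,z+l)$, and use the Cauchy--Schwarz inequality twice. This yields
\[
\mathcal E(z+l)\le Ch\,l^{-3/2}\mathcal E(z)^{3/2}.
\]
Hence $\mathcal E$ is halved within a distance $Ch^{2/3}\mathcal E(z)^{1/3}$. Summing a geometric series, $\mathcal E$ vanishes within a distance of the same order.

By \eqref{small} and \eqref{flux}, $\int_{z_1}^\infty\mathcal E\diff z=o(h^2)$. So $\mathcal E(z_1+Dh/2)=o(h)$, and $\mathcal E$ vanishes beyond $z_1+Dh/2+o(h)$. In that region $u=p=0$ up to time $t_2$. This contradicts $R(t_2)=z_1+Dh+o(h)$. Therefore \eqref{strongshock} holds.

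\emph{Step 3: the entropy.} The Lipschitz map $R$ sends null sets, and the set $\{R'=0\}$, to null sets. So for almost every $z_1\in(R(0+),R(t))$, Steps 1 and 2 apply at $t_1=T(z_1)<t$. By \eqref{entropy}, for almost every $t$ we have $(pv^\gamma)(t',z)\le(pv^\gamma)(t,z)$ for almost every $z$ and $t'<t$. Average this inequality over $(t',z)\in(t_1,t_1+h)\times(z_1-h,z_1)$, a rectangle which lies behind the front. Let $h\to0$ along a small fixed multiple of the scales in Definition \ref{trace}. If $z_1$ is a Lebesgue point of $(pv^\gamma)(t,\cdot)$, we get $(pv^\gamma)(t,z_1)\ge p_-v_-^\gamma$. By \eqref{strongshock}, this is \eqref{heating}.\qed

\end{document}
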